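\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{\textbf{The sharp constant in the geometric rigidity estimate\\ for large exponents}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every dimension $n\geq2$ and for all sufficiently large $p$, the best constant in the $L^p$ rigidity estimate of Friesecke, James and M\"uller on $\R^n$ is exactly $\sqrt{1+(p-1)^2}$. We also find the optimal rate in John's exponential estimate for the rotation of a map with small strain.
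\end{abstract}

\section{Introduction}

The purpose of this paper is to determine how far a deformation of $\R^n$ can be from a rigid motion, given the size of its strain. We use the Frobenius norm $|\cdot|$ on matrices and, for $A\in\R^{n\times n}$, we write
\[
\delta(A)=\dist(A,\SO(n)).
\]
The geometric rigidity estimate, proved in \cite{FJM} for $p=2$ and extended to $1<p<\infty$ in \cite{CS}, says that for every cube $Q$ and every $u\in W^{1,p}(Q;\R^n)$,
\begin{equation}\label{eq:FJM}
\min_{R\in\SO(n)}\|\D u-R\|_{L^p(Q)}\leq C(n,p)\,\|\delta(\D u)\|_{L^p(Q)}.
\end{equation}
The constant does not depend on the cube, so the estimate also holds on $\R^n$, and one can ask for its best constant there. Set
\[
K_p=\sqrt{1+(p-1)^2}.
\]
Our main result is the following.

\begin{theorem}\label{thm:main}
For every $n\geq2$ there is $p_0(n)<\infty$ with the following property. If $p_0(n)\leq p<\infty$, $u\in W^{1,1}_{\mathrm{loc}}(\R^n;\R^n)$ and $\delta(\D u)\in L^p(\R^n)$, then for some $R\in\SO(n)$
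\begin{equation}\label{eq:main}
\|\D u-R\|_{L^p(\R^n)}\leq K_p\,\|\delta(\D u)\|_{L^p(\R^n)}.
\end{equation}
The constant $K_p$ is optimal, and equality holds only for rigid motions.
\end{theorem}

The map $u$ is not assumed to have small strain, to be injective, or to preserve orientation. The constant does not depend on the dimension, and it is approached by infinitesimal planar twists.

The proof also gives a sharp result at the endpoint $p=\infty$. Choose, in a Borel way, a rotation $R(A)$ nearest to $A$. Let $\dist_g$ be the geodesic distance on $\SO(n)$ induced by $|\cdot|$, and put
\[
r(A)=|R(A)-I|,\qquad\theta(A)=\dist_g(R(A),I).
\]

\begin{theorem}\label{thm:John}
For every $n\geq2$ and $\eta\in(0,1)$ there is $C=C(n,\eta)$ such that, if $u(x)=x+\varphi(x)$ with $\varphi$ Lipschitz and compactly supported, and $\delta(\D u)\leq a$ almost everywhere for some $a>0$, then
\begin{equation}\label{eq:John}
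|\{\theta(\D u)>t\}|\leq Ce^{-(1-\eta)t/a}\,|\supp\varphi|\qquad\text{for all }t>0.
\end{equation}
The statement is false if $1-\eta$ is replaced by any number larger than $1$.
\end{theorem}

Exponential decay at some rate $c(n)/a$ goes back to John \cite{John} and John and Nirenberg \cite{JN}. As for \eqref{eq:main}, Lewicka and M\"uller \cite{LM} showed that the best constant is $\sqrt2$ when $n=p=2$. The planar case is special, because $\delta(A)$ dominates the anticonformal part of $A$, which depends linearly on $A$. For this reason, when $n=2$, inequality \eqref{eq:main} holds for all $p\geq2$: it follows from Minkowski's inequality in $L^{p/2}$ and the recent proof of Iwaniec's conjecture by Agazzi et al.\ \cite{Agazzi}. In the planar setting the number $K_p$ appears in the work of Boros, Janakiraman and Volberg \cite{BJV}. For $n\geq3$ the rotations span $\R^{n\times n}$, and no such linear quantity exists. Dimension-free bounds for the linearized estimate, which is Korn's inequality, were obtained by Cassese \cite{Cassese}. I know of no published value of the best constant in the nonlinear estimate for $n\geq3$.

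Theorem \ref{thm:main} answers the question only for large exponents. The threshold $p_0(n)$ is not computed, and nothing is claimed for $n\geq3$ and $p<p_0(n)$.

The proof has two parts. For small rotations we use the minors of middle order, as in \cite{DS,IM,HKL}, together with a truncation inequality for the Beurling--Ahlfors transform on forms. That inequality is a version, for general convex sets, of the projection argument of \cite[Lemma 4]{Agazzi}. We apply it to sets adapted to the curved geometry of $\SO(n)$ and integrate over their size, as in \cite{Burkholder,BMS}, but with a weight which is not a pure power. The modified weight absorbs all the nonlinear errors, at the price of a term supported where the rotation is large. A stopping-time argument shows that this term is exponentially small in $p$, because arcs in $\SO(n)$ are longer than their chords.

\section{Proof}

Unless stated otherwise, constants depend only on $n$. Let $k=\lfloor n/2\rfloor$ and let $\cV$ be the space of linear maps of $\Lambda^k\R^n$, with the Euclidean norm
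\[
|B|^2=\binom{n-2}{k-1}^{-1}\tr(B^TB).
\]
With $*$ denoting the Hodge star, define
\[
X(A)=\Lambda^kA,\qquad Y(A)=*^{-1}(\Lambda^{n-k}A)\,*,\qquad M=\frac{X+Y}2-I,\qquad N=\frac{X-Y}2.
\]
Both $X$ and $Y$ are multiplicative, and on $\SO(n)$ they coincide with an orthogonal representation, which we call $\rho$. The normalization is such that $|X'(I)E|=|E|$ for trace-free $E$. In particular, $\rho\colon\SO(n)\to\cV$ is an isometric immersion, and its image lies in a sphere centered at the origin.

We regard the rows of a $\cV$-valued function as $k$-forms and let
\[
L=\mathrm d\mathrm d^*-\mathrm d^*\mathrm d,\qquad\cS=L(-\Delta)^{-1}
\]
act row by row. Then $L$ is symmetric and $L^2=\Delta^2$, so $\cS$ is an isometric involution of $L^2(\R^n;\cV)$. It is a Calder\'on--Zygmund operator whose kernel is smooth and $(-n)$-homogeneous away from the origin.

\begin{lemma}\label{lem:algebra}
Let $A\in\R^{n\times n}$, $R=R(A)$ and $\delta=\delta(A)$. Then
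\begin{equation}\label{eq:rough}
|N(A)|+|M(A)-(\rho(R)-I)|\leq C(\delta+\delta^n).
\end{equation}
If $\delta\leq1$ then, for some $\mu\in\R$ with $|\mu|\leq C\delta$,
\begin{equation}\label{eq:fine}
|N(A)|\leq\delta+C\delta^2,\qquad|M(A)-(\rho(R)-I)-\mu\rho(R)|\leq C\delta^2.
\end{equation}
Moreover, if $u(x)=x+\varphi(x)$ with $\varphi$ Lipschitz and compactly supported, then $M(\D u)=\cS N(\D u)$.
\end{lemma}

\begin{proof}
We have $A=R(I+E)$ with $E$ symmetric and $|E|=\delta$. Since $X$ and $Y$ are multiplicative polynomials of degree at most $n$, \eqref{eq:rough} follows. Let $E_0$ be the trace-free part of $E$. Diagonalizing $E$, we find for $\delta\leq1$
\[
M(I+E)=\tfrac12(\tr E)I+O(\delta^2),\qquad N(I+E)=X'(I)E_0+\bigl(\tfrac kn-\tfrac12\bigr)(\tr E)I+O(\delta^2).
\]
The two linear terms in $N(I+E)$ are orthogonal, and the identity of $\cV$ has squared norm $\frac{n(n-1)}{k(n-k)}$. Their sum therefore has squared norm $|E_0|^2$ if $n$ is even, and $|E_0|^2+\frac{(\tr E)^2}{n(n+1)}$ if $n$ is odd. Both are at most $\delta^2$, which gives \eqref{eq:fine}.

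Finally, the rows of $X(\D u)$ are wedge products of $k$ of the forms $\mathrm du^i$. The Hodge stars of the rows of $Y(\D u)$ are, up to sign, wedge products of $n-k$ of them. Thus the bounded, compactly supported fields $X(\D u)-I$ and $Y(\D u)-I$ have closed and co-closed rows, respectively. The operator $\cS$ fixes the first field and changes the sign of the second.
\end{proof}

For a compact convex set $\cK\subset\cV$ containing $0$ in its interior, and for $M,N\in\cV$, define
\[
F_\cK(M,N)=
\begin{cases}
\dist(M,\partial\cK)^2-|N|^2&\text{if }M\notin\cK,\\
\min\{0,\dist(M,\partial\cK)^2-|N|^2\}&\text{if }M\in\cK.
\end{cases}
\]
Lemma \ref{lem:truncation} below shows that $F_\cK(\cS N,N)$ has non-positive integral. We compare averages of these functions with
\[
V_p(A)=|A-I|^p-K_p^p\,\delta(A)^p\qquad\text{and}\qquad W_p(A)=(p\,\delta(A))^p\min\{p\,\delta(A),1\}.
\]

\begin{lemma}\label{lem:pointwise}
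There are $t_0,t_1\in(0,1)$ and a continuous family of compact convex neighborhoods $\cK_t$ of $0\in\cV$, $0<t\leq t_1$, all depending only on $n$, with the following property. For every sufficiently large $p$ there is a bounded weight $w\geq0$ such that
\[
U(A)=\int_0^{t_1}F_{\cK_t}(M(A),N(A))\,w(t)\dd t
\]
satisfies
\begin{equation}\label{eq:pointwise}
V_p+\tfrac1{24}W_p\leq U+Cp^3r^p\one_{\{r>t_0\}}\qquad\text{on }\R^{n\times n}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{The sets.} The points $\rho(R)-I$, with $R$ close to $I$, form a smooth submanifold $\mathcal O$ of $\cV$. By the tubular neighborhood theorem, each $G$ in a small ball $\mathcal B\subset\cV$ centered at $0$ can be written uniquely as $G=\rho(R_G)-I+\nu_G$, with $R_G$ close to $I$ and $\nu_G$ small and normal to $\mathcal O$ at $\rho(R_G)-I$. Put
\[
y(G)=\bigl(|R_G-I|^2+|\nu_G|^2\bigr)^{1/2}.
\]
The function $y^2$ is smooth and equals $|G|^2+O(|G|^3)$, so it is uniformly convex if $\mathcal B$ is small. The differential of $G\mapsto R_G$ vanishes on normal vectors and has norm at most $1+C|\nu_G|$. Hence $\frac12\nabla(y^2)$ is the sum of $\nu_G$ and a tangent vector of length at most $(1+C|\nu_G|)|R_G-I|$. It follows that
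\begin{equation}\label{eq:gradient}
|\nabla y(G)|\leq1+C\dist(G,\mathcal O)\leq2\qquad\text{in }\mathcal B\setminus\{0\}.
\end{equation}
For $0<t\leq t_1$ we set $\cK_t=\{G\in\mathcal B:y(G)\leq t\}$. The small number $t_1$ will be fixed below, and none of the constants in this proof depends on it. We take $t_0=t_1/100$.

\emph{The weight.} For $0\leq\xi\leq2$ let
\[
h(\xi)=\Bigl(\bigl(1-\tfrac\xi p\bigr)^2+\bigl(\tfrac\xi p\bigr)^2\Bigr)^{p/2},\qquad\gamma=h(1)=\Bigl(\frac{K_p}p\Bigr)^p,\qquad\alpha=p\gamma-h'(1).
\]
As $p\to\infty$ we have $h(\xi)\to e^{-\xi}$ in $C^2([0,2])$, so both $\gamma$ and $\alpha/p$ tend to $1/e$. Define
\[
w(t)=\tfrac12\alpha\,p(p-1)(p-2)\,t^{p-3}\Bigl(1-\frac t{t_1}\Bigr),\qquad\text{so that}\qquad0\leq w(t)\leq Cp^4t^{p-3}.
\]

Now fix $A$, omit it from the notation, and write $F_t=F_{\cK_t}(M,N)$. If $r$ and $\delta$ are small, then $M\in\mathcal B$, and we write $y=y(M)$. Since $\mathcal O+I$ lies in a sphere centered at $0$, the vector $\rho(R)$ is normal to $\mathcal O$ at $\rho(R)-I$. Thus \eqref{eq:fine} and \eqref{eq:gradient} give
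\begin{equation}\label{eq:y-r}
r-C\delta^2\leq y\leq r+C\delta.
\end{equation}
If moreover $t\geq y+3\delta$, then $M\in\cK_t$ and $\dist(M,\partial\cK_t)\geq\frac32\delta\geq|N|$, so $F_t=0$. Consequently there is $C_0$ such that, for arbitrary $A$, we have $F_t=0$ whenever $r+C_0\delta\leq t\leq t_1$. Since $F_t\geq-|N|^2$ always,
\begin{equation}\label{eq:crude}
U\geq-Cp^3|N|^2\min\{1,r+C_0\delta\}^{p-2}.
\end{equation}
We distinguish three cases, taking $p$ large throughout.

\emph{Case 1: $p\delta\geq2r$.} Both $|A-I|$ and $r+C_0\delta$ are at most $\frac23p\delta$. By \eqref{eq:rough} and \eqref{eq:crude}, treating $\delta\leq1$ and $\delta>1$ separately, we get $U\geq-Cp^3(\frac23p\delta)^p$. Therefore
\[
V_p-U\leq\bigl(Cp^3(\tfrac23)^p-\gamma\bigr)(p\delta)^p\leq-\tfrac1{24}W_p.
\]

\emph{Case 2: $p\delta<2r$ and $r>t_0$.} Here $V_p+\frac1{24}W_p\leq(r+\delta)^p\leq e^2r^p$. Also $\delta\leq1$, so \eqref{eq:crude} gives $U\geq-Cp^3r^p$.

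\emph{Case 3: $p\delta<2r$ and $r\leq t_0$.} Introduce the variables
\[
s=y+\delta,\qquad\sigma=\frac s{t_1},\qquad\xi=\frac{p\delta}s,\qquad z=p(\xi-1),\qquad\psi=\xi^p-1-z.
\]
By \eqref{eq:y-r} we have $r\leq s\leq2t_0$, so $0\leq\xi\leq2$ and $\sigma\leq1/50$.

We first estimate $V_p$. Write $A=R(I+E)$ as before. The symmetric part of $I-R^T$ is $\frac12(R-I)^T(R-I)$, and so, by \eqref{eq:y-r},
\[
|A-I|^2=r^2+\delta^2+2(I-R^T):E\leq r^2+\delta^2+r^2\delta\leq(y^2+\delta^2)(1+C\delta).
\]
Since $p\delta\leq2s\leq1$, this yields
\begin{equation}\label{eq:V}
V_p\leq s^p\bigl(h(\xi)-\gamma\xi^p\bigr)+Cs^{p+1}.
\end{equation}

Next we estimate $U$. Let $D=\dist(M,\partial\cK_t)$. The segment from $M$ to a nearest point of $\partial\cK_t$ stays within distance $C\delta+D$ of $\mathcal O$, so \eqref{eq:gradient} gives $|y-t|\leq D(1+C(\delta+D))$. Whether or not $D\leq|y-t|$, it follows that $D^2\geq(y-t)^2-C(\delta+|y-t|)^3$. Together with \eqref{eq:fine}, this shows that
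\[
F_t\geq\bigl((y-t)^2-\delta^2\bigr)\one_{\{t<s\}}-C(\delta+|y-t|)^3\one_{\{t<T\}},\qquad T=y+3\delta\leq s\bigl(1+\tfrac4p\bigr).
\]
The integral of the last term against $w$ is at most
\[
Cp^4\int_0^Tt^{p-3}(4\delta+T-t)^3\dd t\leq Cs^{p+1}.
\]
For the main term we use, with $q=p$ and $q=p+1$, the identity
\begin{equation}\label{eq:levels}
\int_0^{x+y}t^{q-3}\bigl((y-t)^2-x^2\bigr)\dd t=\frac{2(x+y)^{q-1}(x+y-qx)}{q(q-1)(q-2)},\qquad x,y\geq0,\quad q>2.
\end{equation}
We obtain
\begin{equation}\label{eq:U}
U\geq s^p\bigl(\alpha(1-\xi)+b\,\sigma(z+\xi)\bigr)-Cs^{p+1},\qquad b=\frac{\alpha(p-2)}{p(p+1)}\in\bigl[\tfrac13,\tfrac12\bigr].
\end{equation}

It remains to compare \eqref{eq:V} and \eqref{eq:U}. By Taylor's formula,
\[
\psi=p(p-1)(\xi-1)^2\int_0^1(1-\lambda)(1-\lambda+\lambda\xi)^{p-2}\dd\lambda\geq(p-1)(\xi-1)^2.
\]
The choice of $\alpha$ then gives
\[
\alpha(1-\xi)+\gamma\xi^p-h(\xi)=\gamma\psi-\bigl(h(\xi)-h(1)-h'(1)(\xi-1)\bigr)\geq\gamma\psi-C(\xi-1)^2\geq\frac\psi3.
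\]
We claim that
\[
\frac\psi3+b\,\sigma(z+\xi)\geq\frac\psi6+\frac\sigma{12}.
\]
If $z\geq-\frac12$, this holds because $z+\xi\geq\frac14$. Suppose that $z<-\frac12$. As a function of $z$, $\psi$ is convex, vanishes at $0$, and is at least $\frac1{16}$ at $-\frac12$. Thus $\psi\geq|z|/8\geq\frac1{16}\geq\sigma$, and the left-hand side is at least $\psi/3-4\sigma\psi\geq\psi/4$. This proves the claim.

We have shown that $U-V_p\geq s^p(\psi/6+\sigma/12-C_1s)$ for some $C_1=C_1(n)$. Fix $t_1\leq1/(12(C_1+1))$, so that $\sigma/12-C_1s\geq s$. Then
\[
U-V_p\geq\tfrac16s^{p+1}(1+\psi).
\]
Finally, $\xi^p\geq2z$: this is trivial for $z\leq0$, and for $z>0$ we have $\xi^p\geq(1+z/2)^2\geq2z$. Equivalently, $\xi^p\leq2(1+\psi)$. Hence $W_p\leq(\xi s)^{p+1}\leq4s^{p+1}(1+\psi)$, and \eqref{eq:pointwise} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $u(x)=x+\varphi(x)$ with $\varphi\in C_c^\infty$. By Lemma \ref{lem:algebra} and Lemma \ref{lem:truncation} below, $\int U(\D u)\dd x\leq0$. Integrating \eqref{eq:pointwise} and using Lemma \ref{lem:large} below, we find
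\[
\int V_p(\D u)\dd x+\frac1{24}\int W_p(\D u)\dd x\leq Cp^3e^{-cp}\int W_p(\D u)\dd x.
\]
For large $p$, therefore,
\begin{equation}\label{eq:remainder}
\int|\D u-I|^p\dd x+\frac1{48}\int W_p(\D u)\dd x\leq K_p^p\int\delta(\D u)^p\dd x.
\end{equation}
For general $u$, we apply \eqref{eq:FJM} on an increasing sequence of cubes and use Fatou's lemma to find $R\in\SO(n)$ with $\D u-R\in L^p(\R^n)$. We may assume that $R=I$. Since $n\geq2$, the field $\D u-I$ is an $L^p$-limit of gradients of test functions: subtract from $u-x$ its mean on a large annulus, cut off there using Poincar\'e's inequality, and mollify. Thus \eqref{eq:remainder} holds for $u$. This proves \eqref{eq:main}, and equality forces $\delta(\D u)=0$ and hence $\D u=R$.

To see that $K_p$ is optimal, write $x=(\zeta,x')\in\C\times\R^{n-2}$ and $\varrho=|\zeta|$. Consider the twists
\begin{equation}\label{eq:twist}
u(x)=\bigl(e^{i\chi(x'/\Lambda)\vartheta(\varrho)}\zeta,\ x'\bigr),
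\end{equation}
where $\vartheta$ is Lipschitz with bounded support, $0\leq\chi\leq1$ is a smooth cutoff equal to $1$ near $0$, and $\Lambda$ is large. If $n=2$ we omit $\chi$. Here $\D u=I$ outside a compact set, so only $R=I$ is possible in \eqref{eq:main}. Replace $\vartheta$ by $\varepsilon\vartheta$, let $\varepsilon\to0$, and then let $\Lambda\to\infty$. The quotient $\|\D u-I\|_p^p/\|\delta(\D u)\|_p^p$ tends to
\[
\frac{\int_0^\infty\bigl(\vartheta^2+(\vartheta+\varrho\vartheta')^2\bigr)^{p/2}\varrho\dd\varrho}{\int_0^\infty\bigl(\frac12(\varrho\vartheta')^2\bigr)^{p/2}\varrho\dd\varrho}.
\]
Take $\vartheta=\max\{\varrho,\varrho_0\}^{-2/p}$ for $\varrho\leq1$ and $\vartheta=(2-\varrho)_+$ for $\varrho>1$. As $\varrho_0\to0$, both integrals diverge logarithmically and their quotient tends to $\bigl(\frac12(p^2+(p-2)^2)\bigr)^{p/2}=K_p^p$.
\end{proof}

We now estimate the contribution of large rotations.

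\begin{lemma}\label{lem:large}
Let $t_0\in(0,1)$. There is $c=c(n,t_0)>0$ such that, for all $p$ large enough in terms of $n$ and $t_0$, and all $u(x)=x+\varphi(x)$ with $\varphi$ Lipschitz and compactly supported,
\[
\int_{\{r(\D u)>t_0\}}r(\D u)^p\dd x\leq e^{-cp}\int_{\R^n}W_p(\D u)\dd x.
\]
\end{lemma}

\begin{proof}
We regard $\delta,r,\theta,M,N,W_p$ as functions of $x$, and write $f_Q$ for the mean of $f$ on a cube $Q$. Fix $\eta\in(0,\frac1{20})$. Since $\rho$ is an isometric immersion, we can choose $\tau\in(0,t_0]$ such that
\begin{equation}\label{eq:chord}
|\rho(R)-\rho(R')|\geq(1-\eta)\dist_g(R,R')\qquad\text{whenever }\dist_g(R,R')\leq2\tau.
\end{equation}
Put $\ell=\eta\tau$. From now on, constants may depend also on $\eta$ and $\tau$.

\emph{Stopping cubes.} Call a dyadic cube \emph{good} if $\delta^2+\delta^{2n}$ has mean at most $\kappa^2$ on it and on all its dyadic ancestors. Let $R_Q=R((\D u)_Q)$, which minimizes $\|\D u-R\|_{L^2(Q)}$ over $\SO(n)$. If $Q$ is good, then $(|\D u-R_Q|^2)_Q\leq C(n)\kappa^2$ by \eqref{eq:FJM}. Using also \eqref{eq:rough}, we can fix $\kappa>0$ so small that every good cube $Q$, with parent $\widehat Q$, satisfies
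\begin{equation}\label{eq:good}
\dist_g(R_Q,R_{\widehat Q})\leq\eta\ell,\qquad|M_Q-(\rho(R_Q)-I)|\leq\eta\ell.
\end{equation}
We also require $A\mapsto R(A)$ to be continuous on $\{\delta(A)\leq2\kappa\}$.

For $t>0$, let $\cQ(t)$ be the family of maximal good cubes with $\dist_g(R_Q,I)>t$, and let $m(t)$ be the measure of their union. Maximal cubes exist because $R_Q\to I$ as $|Q|\to\infty$. By \eqref{eq:good},
\begin{equation}\label{eq:stop}
t<\dist_g(R_Q,I)\leq t+\eta\ell\qquad\text{for }Q\in\cQ(t).
\end{equation}

Let $0<a\leq a_0$, where $a_0\leq\kappa/2$ is a sufficiently small constant, and set
\[
\mathcal E(a)=\int_{\{\delta>a\}}(\delta^2+\delta^{2n})\dd x,\qquad N'=N\one_{\{\delta\leq a\}},\qquad N''=N-N'.
\]
We have $\delta^2+\delta^{2n}\leq\kappa^2/2$ on $\{\delta\leq a\}$. By the dyadic maximal inequality, the cubes which are not good therefore cover a set of measure at most $C\mathcal E(a)$. At almost every other point $x$ we have $R_Q\to R(\D u(x))$ as $Q$ shrinks to $x$. Thus
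\begin{equation}\label{eq:tail}
|\{\theta>t\}|\leq m(t)+C\mathcal E(a).
\end{equation}
Let $B$ be the union of the dyadic cubes $Q$ with $|(\cS N'')_Q|>\eta\ell$. Since $\cS$ is an isometry, \eqref{eq:rough} gives $|B|\leq C\mathcal E(a)$. By \eqref{eq:chord}--\eqref{eq:stop} and the identity $M=\cS N'+\cS N''$,
\begin{equation}\label{eq:start}
|(\cS N')_Q|\geq(1-3\eta)\tau\qquad\text{for all }Q\in\cQ(\tau)\text{ with }Q\not\subset B.
\end{equation}

\emph{One step.} We claim that, for all $t>0$ and $0<a\leq a_0$,
\begin{equation}\label{eq:step}
m(t+\ell)\leq Ce^{-(1-10\eta)\ell/a}\,m(t)+C\mathcal E(a).
\end{equation}
Each cube of $\cQ(t+\ell)$ lies in some $Q\in\cQ(t)$. Fix such a $Q$, and consider the maximal good cubes $P\subset Q$ with $\dist_g(R_P,R_Q)>(1-\eta)\ell$. They are disjoint, and by \eqref{eq:stop} they cover the cubes of $\cQ(t+\ell)$ contained in $Q$. By maximality, $\dist_g(R_P,R_Q)\leq\ell$. Hence \eqref{eq:chord} and \eqref{eq:good} give
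\[
|M_P-M_Q|\geq(1-4\eta)\ell.
\]
Split
\[
M=f+g+\cS N'',\qquad f=\cS(N'\one_{3Q}),\qquad g=\cS(N'\one_{\R^n\setminus3Q}).
\]
By \eqref{eq:fine} we have $|N'|\leq(1+\eta)a$. The $L^2$ bound gives $|f_Q|\leq C(n)a$, and the smoothness of the kernel shows that $g$ oscillates by at most $C(n)a$ on $Q$. Both quantities are at most $\eta\ell$ if $a_0$ is small. If $P\not\subset B$, then the means of $\cS N''$ on $P$ and on $Q$ also have norm at most $\eta\ell$, and we conclude that
\[
|f_P|\geq(1-8\eta)\ell.
\]
Now apply \eqref{eq:exp} below to $N'\one_{3Q}$, with $\beta=(1-2\eta)/a$. Writing $\Phi(s)=e^s-1-s$ and using Jensen's inequality on each $P$, we get
\[
\Phi\bigl((1-10\eta)\ell/a\bigr)\sum_{P\not\subset B}|P|\leq\int\Phi(\beta|f|)\dd x\leq\frac2\eta\,|3Q|.
\]
For small $a_0$ the first factor is at least $\frac12e^{(1-10\eta)\ell/a}$. Summing over $Q$ proves \eqref{eq:step}.

\emph{Iteration.} Put $\mathcal W=\int W_p\dd x$. If $p\geq2n$ and $\tau/2\leq\lambda\leq p$, then on $\{\delta>\lambda/p\}$ we have $\delta^2+\delta^{2n}\leq2(p\delta/\lambda)^p$ and $\min\{p\delta,1\}\geq\tau/2$. Hence
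\begin{equation}\label{eq:error}
\mathcal E(\lambda/p)\leq C\lambda^{-p}\,\mathcal W.
\end{equation}
First take $a=\tau/p$. Then $|N'|\leq(1+C/p)\,\delta\one_{\{p\delta\leq1\}}$, so \eqref{eq:Lq} below gives $\int|\cS N'|^{p+1}\dd x\leq C\mathcal W$. By \eqref{eq:start} and \eqref{eq:error},
\[
\tau^pm(\tau)\leq C(1-3\eta)^{-p}\,\mathcal W.
\]
Next let $\tau_j=\tau+j\ell$ for $0\leq j\leq J$, where $J$ is the first index for which $\tau_J$ exceeds the geodesic diameter of $\SO(n)$. The number $J$ does not depend on $p$, and $\tau_{j+1}\leq(1+\eta)\tau_j$. For large $p$ we may use \eqref{eq:step} with $t=\tau_j$ and $a=(1-10\eta)\tau_j/p$. Since $e^{-p\ell/\tau_j}\leq(\tau_j/\tau_{j+1})^p$, we obtain
\[
\tau_{j+1}^pm(\tau_{j+1})\leq C\tau_j^pm(\tau_j)+C\omega^p\,\mathcal W,\qquad\omega=\frac{1+\eta}{1-10\eta}.
\]
By induction, \eqref{eq:tail} and \eqref{eq:error}, we have $\tau_j^p|\{\theta>\tau_j\}|\leq C\omega^p\mathcal W$ for all $j\leq J$. Therefore
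\[
\int_{\{\theta>\tau\}}\theta^p\dd x\leq\sum_{j<J}\tau_{j+1}^p|\{\theta>\tau_j\}|\leq C\bigl((1+\eta)\omega\bigr)^p\,\mathcal W.
\]

Since $\SO(n)$ lies in a sphere of radius $\sqrt n$, we have $\theta\geq2\sqrt n\arcsin\bigl(r/(2\sqrt n)\bigr)$. So there is $\omega_0=\omega_0(n,t_0)>1$ such that $\theta\geq\omega_0r>\tau$ on $\{r>t_0\}$. The lemma follows on choosing $\eta$ so small that $(1+\eta)\omega<\omega_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:John}]
It suffices to prove \eqref{eq:John} for small $\eta$, with $11\eta$ in place of $\eta$. We keep the notation of the last proof, with $t_0=\frac12$. The function $\theta$ is bounded and vanishes outside $\supp\varphi$, so we may assume that $a\leq a_0$. Then $\mathcal E(a)=0$ and $N=N'$. With $\beta=(1-2\eta)/a$, inequality \eqref{eq:exp} gives
\[
\int\Phi(\beta|M|)\dd x\leq C|\supp\varphi|.
\]
By \eqref{eq:start} and Jensen's inequality, $m(\tau)\leq Ce^{-(1-10\eta)\tau/a}|\supp\varphi|$. By \eqref{eq:step}, the same bound holds with each $\tau_j$ in place of $\tau$. Since $\tau_{j+1}\leq(1+\eta)\tau_j$, \eqref{eq:tail} proves the estimate for $t\geq\tau$. For $t<\tau$, \eqref{eq:rough} and \eqref{eq:chord} give $|M|\geq(1-\eta)t-Ca$ on $\{t<\theta\leq\tau\}$. The estimate then follows from Chebyshev's inequality, because $\int_{\supp\varphi}e^{\beta|M|}\dd x\leq C|\supp\varphi|$.

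For the last assertion, take \eqref{eq:twist} with $\vartheta=\min\{2,\varepsilon\log_+(1/\varrho)\}$ and $\Lambda$ very large in terms of $\varepsilon$. Up to an error $O(1/\Lambda)$, the matrix $\D u$ is a rotation by the angle $\chi\vartheta$ composed with a simple shear of size at most $\varepsilon$. Thus $\delta(\D u)\leq a=\varepsilon/\sqrt2+O(\varepsilon^2)$ and $\theta(\D u)=\sqrt2\,\chi\vartheta+O(\varepsilon)$. The set $\{\theta>\sqrt2\}$ therefore occupies at least a fraction
\[
ce^{-2/\varepsilon}=ce^{-(1+o(1))\sqrt2/a}
\]
of $\supp\varphi$ as $\varepsilon\to0$, which excludes any larger rate.
\end{proof}

It remains to prove the truncation inequality. When $\cK$ is a ball, $F_\cK$ is, up to a change of sign and quadratic terms with zero integral, the integrand shown to be quasiconvex in the plane in \cite{Agazzi}; a projection lemma for forms is given in \cite[Lemma 2.2]{HKL}. We run the translation argument of \cite{Agazzi} on a decomposition of Br\'ezis--Strauss type \cite{BS}, of the kind used for weak-type estimates in \cite{OSS,BHV}.

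\begin{lemma}\label{lem:truncation}
Let $\cK\subset\cV$ be compact and convex, with $0$ in its interior. For all $N\in L^2(\R^n;\cV)$,
\begin{equation}\label{eq:truncation}
\int_{\R^n}F_\cK(\cS N,N)\dd x\leq0.
\end{equation}
If $N$ is also bounded and compactly supported, then
\begin{align}
\|\cS N\|_{L^q}&\leq q\,\|N\|_{L^q}&&\text{for }2<q<\infty,\label{eq:Lq}\\
\int_{\R^n}\bigl(e^{\beta|\cS N|}-1-\beta|\cS N|\bigr)\dd x&\leq\frac{2\,|\{N\neq0\}|}{1-\beta\|N\|_{L^\infty}}&&\text{for }0<\beta<\|N\|_{L^\infty}^{-1}.\label{eq:exp}
\end{align}
\end{lemma}

\begin{proof}
The function $F_\cK$ is continuous, vanishes near $(0,0)$ and has quadratic growth. By density, it is enough to prove \eqref{eq:truncation} when $N=Lv$ and $M=\cS N=-\Delta v$ for some $v\in C_c^\infty(\R^n;\cV)$. We regard $v$ as a function on a large flat torus $\mathbb T$.

Let $H(\zeta)=\max_{G\in\cK}G\cdot\zeta$. This function is convex and Lipschitz, and $H(\zeta)\geq c|\zeta|$. Since $M$ has mean zero, the functional
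\[
\int_{\mathbb T}\bigl(\tfrac12|\D f|^2+H(f)-M\cdot f\bigr)\dd x
\]
has a minimizer $f\in W^{1,2}(\mathbb T;\cV)$. Its Euler--Lagrange condition is
\[
G:=M+\Delta f\in\partial H(f)\qquad\text{a.e.}
\]
Thus $G\in\cK$ almost everywhere, so $f\in W^{2,2}$, and $G\in\partial\cK$ almost everywhere on $\Omega=\{f\neq0\}$. Almost everywhere outside $\Omega$ we have $\D^2f=0$, and hence $Lf=0$ and $M=G\in\cK$.

By the monotonicity of $\partial H$, for every $\tau\neq0$ and every coordinate vector $e_i$,
\begin{align*}
0&\leq\int_{\mathbb T}\bigl(G(x+\tau e_i)-G(x)\bigr)\cdot\bigl(f(x+\tau e_i)-f(x)\bigr)\dd x\\
&=\int_{\mathbb T}G(x)\cdot\bigl(2f(x)-f(x+\tau e_i)-f(x-\tau e_i)\bigr)\dd x.
\end{align*}
The second difference quotients of $f$ converge in $L^2$, so $\int_{\mathbb T}G\cdot(-\Delta f)\dd x\geq0$. Now $G=-\Delta(v-f)$ and $N-Lf=L(v-f)$. Since $L^2=\Delta^2$, it follows that
\[
\int_{\mathbb T}(N-Lf)\cdot Lf\dd x=\int_{\mathbb T}G\cdot(-\Delta f)\dd x\geq0,\qquad\int_{\mathbb T}|Lf|^2\dd x=\int_{\mathbb T}|M-G|^2\dd x.
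\]
All these integrands vanish outside $\Omega$. Expanding $|N|^2=|(N-Lf)+Lf|^2$, we get
\[
\int_\Omega|N|^2\dd x\geq\int_\Omega|M-G|^2\dd x\geq\int_\Omega\dist(M,\partial\cK)^2\dd x.
\]
Hence $\int_\Omega F_\cK(M,N)\dd x\leq0$. Outside $\Omega$ we have $F_\cK(M,N)\leq0$, because $M\in\cK$ there. This proves \eqref{eq:truncation}.

Now let $N$ be bounded and compactly supported, and put $s=|N|+|\cS N|$. By Calder\'on--Zygmund theory, $s\in L^q$ for all $2\leq q<\infty$. If $\cK$ is the ball of radius $t$ centered at $0$, then
\[
F_\cK(\cS N,N)=\bigl((|\cS N|-t)^2-|N|^2\bigr)\one_{\{t<s\}}.
\]
Integrating \eqref{eq:truncation} against $t^{q-3}\dd t$ and using \eqref{eq:levels}, we find
\[
\int s^q\dd x\leq q\int s^{q-1}|N|\dd x\qquad\text{for }q>2.
\]
H\"older's inequality gives \eqref{eq:Lq}. Moreover $\int s^2\dd x\leq4\int|N|^2\dd x$, so by induction
\[
\int s^q\dd x\leq2\,q!\,\|N\|_{L^\infty}^q\,|\{N\neq0\}|\qquad\text{for all integers }q\geq2.
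\]
Multiplying by $\beta^q/q!$ and summing over $q$ gives \eqref{eq:exp}.
\end{proof}

\end{document}
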